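\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{restated}[2]{\par\medskip\noindent\textbf{#1~\ref{#2}.}\ \itshape}{\par\medskip}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\title{Random Edge Substitution:\\
uniqueness and rapid mixing of the random-cluster model\\
for cluster weights near one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

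\begin{abstract}
We renormalise the random-cluster model on an arbitrary graph by a random edge substitution.
We prove that there is an absolute constant $q_0>1$ such that, for $1\le q\le q_0$, the covariance matrix of the edge variables is bounded uniformly over all finite graphs and all edge weights.
It follows that the model on $\Z^d$ has a unique infinite-volume measure for every $d$ and every $p$, including the critical point, so its phase transition has no latent heat.
The same estimate gives polynomial mixing of the Glauber dynamics on every graph, and a fully polynomial randomised approximation scheme for the Tutte polynomial when $x,y>1$ and $1<(x-1)(y-1)\le q_0$.
\end{abstract}
\tableofcontents

\section{Introduction}

Around 1970, Fortuin and Kasteleyn~\cite{FK} placed percolation and the Ising and Potts models in a single family.
Given a finite graph $G=(V,E)$, edge weights $v_e>0$ and a cluster weight $q>0$, the \emph{random-cluster measure} is
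\[
 \phi_G(\omega):=\frac1{Z_G}\,q^{k(\omega)}\prod_{e\in\omega}v_e,\qquad \omega\subseteq E,
\]
where $k(\omega)$ counts the components of $(V,\omega)$.
Edges of $\omega$ are called open, $\omega_e$ is the indicator that $e$ is open, and $p_e:=v_e/(1+v_e)$.
The value $q=1$ gives Bernoulli percolation and $q=2$ gives the Ising model.

In 1996, Bollob\'as, Grimmett and Janson~\cite{BGJ} showed that the transition on the complete graph is of first order exactly when $q>2$.
On $\Z^d$ one expects a threshold $Q(d)>1$ below which the transition is continuous and the free and wired measures agree for every $p$; see~\cite[Chapters~5 and~6]{Grimmett}.
In the plane this is known, with $Q(2)=4$~\cite{DST,DGHMT}, and in every dimension uniqueness fails at the critical point for large $q$~\cite{LMMRS}.
For $d\ge3$, uniqueness at all $p$ is trivial when $q=1$ and is a theorem when $q=2$~\cite{ADS,Bodineau,Raoufi}.
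To our knowledge it has not been proved for any other $q>1$, however close to $1$.

The same gap appears in approximate counting.
The partition function can be approximated on all graphs for $q\le1$~\cite{ALOV} and for $q=2$~\cite{JS}, where the Glauber dynamics also mixes rapidly~\cite{GuoJ}.
For $q>2$ the problem is \#BIS-hard~\cite{GJ} and the dynamics can be exponentially slow~\cite{GLP}.
The interval $1<q<2$ is left open by these results.

In 2026, Neroli~\cite{Neroli}, extending work of Hambly and Kumagai~\cite{HK}, analysed percolation on hierarchical lattices through an exact random edge substitution in which only the live edges need to be followed.
One step multiplies the volume by the number $m$ of rule edges, and multiplies a perturbation of $p$ by the pivotal multiplier $\varphi'(p_c)$.
The strict inequality $\varphi'(p_c)^2<m$, compounded over the levels, then controls a second derivative~\cite[Section~2 and Appendix~A]{Neroli}.

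We seek a counterpart of this inequality from~\cite{Neroli} on graphs with no hierarchical structure.
Three quantities are involved:
\begin{itemize}
\item the probability $r$ that an edge survives the substitution, whose reciprocal plays the part of the pivotal multiplier;
\item the number $L$ of live edges after the substitution, which plays the part of the volume;
\item the covariances between distinct edges, which vanish at $q=1$.
\end{itemize}
We show that $L$ falls faster than $r^2$ on every graph, and that this margin keeps the covariances small when $q$ is near one.

\subsection{Two small examples}

Consider the \emph{digon}, formed by two parallel edges, and the triangle.
Keep each edge with probability $r$, and otherwise contract or delete it with equal probabilities.
Table~\ref{tab:examples} records the outcome, together with the covariance of two distinct edges when all weights equal one.

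\begin{table}[h]
\centering
\begin{tabular}{lccc}
\toprule
 & $\Cov(\omega_e,\omega_f)$ & probability of a digon & probability of a triangle\\
\midrule
Digon & $\dfrac{q-1}{(q+3)^2}$ & $r^2$ & $0$\\[2.5ex]
Triangle & $\dfrac{q^2-1}{(q^2+3q+4)^2}$ & $\tfrac32r^2(1-r)$ & $r^3$\\[1.5ex]
\bottomrule
\end{tabular}
\caption{The digon and the triangle under random substitution.}
\label{tab:examples}
\end{table}

A given pair of edges survives with probability $r^2$.
Recovering a sum over pairs from the substituted graph therefore costs a factor $r^{-2}$.
Digons survive at exactly this rate, but their covariance is explicit and of order $q-1$.
The triangle survives at the smaller rate $r^3$.
This suggests setting the digons aside and asking whether everything else disappears faster than $r^2$.

\subsection{Random edge substitution}

Unless stated otherwise, graphs are finite and undirected, and may have loops and parallel edges.
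A loop is a cycle of length one.

\begin{definition}\label{def:rule}
For $r\in(0,1]$, let $G[r]$ be the random minor of $G$ in which, independently, each edge is kept with probability $r$, contracted with probability $(1-r)/2$ and deleted with probability $(1-r)/2$.
\end{definition}

This rule differs from those of~\cite{Neroli} in that it may identify the two ends of an edge.
It can be iterated: $G[r][r']$ has the law of $G[rr']$.

\begin{definition}\label{def:live}
Two edges belong to the same \emph{block} if they are equal or lie on a common cycle.
An edge is \emph{live} if its block has at least three edges.
The \emph{core} of $G$ is the subgraph formed by its live edges, and $L(G)$ is their number.
\end{definition}

The blocks outside the core are loops, bridges and digons.

\subsection{Main results}

Section~\ref{sec:prelim} collects the standard facts that we use.
Section~\ref{sec:shrink} proves the counterpart, on a general graph, of the inequality $\varphi'(p_c)^2<m$.

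\begin{restated}{Theorem}{thm:shrink}
There are absolute constants $\gamma\in(0,1]$ and $C$ such that $\E L(G[r])\le Cr^{2+\gamma}|E|$ for every graph $G$ and every $r\in(0,1]$.
\end{restated}

Section~\ref{sec:cov} turns this into our principal estimate.

\begin{restated}{Theorem}{thm:cov}
There is an absolute constant $q_0\in(1,2)$ such that, for every $q\in[1,q_0]$, every graph, all positive edge weights and all real numbers $a_e$,
\[
 \Var\Bigl(\sum_{e}a_e\omega_e\Bigr)\le3\sum_{e}a_e^2 .
\]
\end{restated}

Section~\ref{sec:consequences} applies the estimate to the two problems described above.
Write $\phi^0_{p,q}$ and $\phi^1_{p,q}$ for the free and wired measures on an infinite graph with all $p_e=p$.

\begin{restated}{Theorem}{thm:unique}
Let $1\le q\le q_0$.
On $\Z^d$, and on every infinite, connected, locally finite, amenable quasi-transitive graph, $\phi^0_{p,q}=\phi^1_{p,q}$ for all $p\in(0,1)$.
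On $\Z^d$, the pressure per edge is continuously differentiable in $t=\log(p/(1-p))$, and its derivative is $3$-Lipschitz.
\end{restated}

Thus there is no latent heat and the specific heat is bounded, in every dimension.

\begin{restated}{Theorem}{thm:mix}
Let $1\le q\le q_0$.
On a graph with $m$ edges and $\kappa:=1+\max_e|\log v_e|$, the heat-bath Glauber dynamics has relaxation time at most $C(\kappa m)^{1+C(q-1)}$, where $C$ is an absolute constant.
\end{restated}

Corollary~\ref{cor:fpras} deduces the approximation scheme.

\subsection{Scope and earlier methods}

The constant $q_0$ is effective but extremely close to one, and we do not cover the whole interval $(1,2)$.
We exclude a jump of the edge density, but we do not prove that the order parameter vanishes at the critical point.
For $q=1$ the latter statement is the subject of the recent preprint~\cite{OpenAI}, which is not used here.

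Several earlier ideas enter the proof.
The minor $G[r]$ is a random restriction, as in shrinkage theorems for read-once formulae~\cite{HRY}; it also underlies the study of planar near-critical percolation in~\cite{GPS}.
Lemma~\ref{lem:regular} uses the cluster-by-cluster change of parameter behind the argument of Aizenman, Kesten and Newman~\cite{AKN}; see also~\cite{Cerf,Hutchcroft}.
Lemma~\ref{lem:terminals} uses the sampling argument of Karger, Klein and Tarjan~\cite{KKT}.
Bounding covariances by conditioning on one variable at a time is the trickle-down method~\cite{Oppenheim,CE}, and the passage to a spectral gap is due to Anari, Liu and Oveis Gharan~\cite{ALO}.

\section{Preliminaries: the random-cluster model under substitution}\label{sec:prelim}

Subsection~\ref{sec:minors} explains why taking minors is an exact renormalisation.
Subsection~\ref{sec:sp} reduces arbitrary edge weights to weights in a fixed interval.
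Throughout, $q=1+\eps\in[1,2]$, and $C$ denotes an absolute constant whose value may change from line to line.

\subsection{From conditioning to minors}\label{sec:minors}

Let $\nu(\omega):=|\omega|-|V|+k(\omega)$ be the nullity of $\omega$, that is, its number of independent cycles.
We use the following standard properties of blocks; see~\cite[Chapter~4]{Oxley}.
Nullity is additive over blocks.
Every block of a minor is contained in a block of the original graph, and the blocks arising inside a given block depend only on the operations performed there.
In particular, $L$ cannot increase when a minor is taken, and $L(G[r])$ is unchanged in law if $G$ is replaced by its core.

\begin{lemma}[See {\cite[Chapter~3]{Grimmett}}]\label{lem:standard}
The measure $\phi_G$ has the following properties.
\begin{enumerate}
\item Given the other edges, $e$ is open with probability $v_e/(1+v_e)$ if its ends are joined by other open edges, and with probability $v_e/(q+v_e)$ otherwise.
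\item Given the states of some edges, the remaining edges have the random-cluster law of the minor obtained by contracting the given open edges and deleting the given closed ones.
\item $\Cov(\omega_e,\omega_f)\ge0$ for all edges $e,f$.
\item Different blocks are independent, and each has its own random-cluster law.
\end{enumerate}
\end{lemma}

The last property follows from the additivity of nullity.
To \emph{reveal} an edge will mean to observe its state and pass to the minor in property~2.

We call the weights \emph{moderate} if $v_e\in[1/2,2]$ for all $e$.
In that case $p_e\in[1/3,2/3]$, and property~1 shows that, under any conditioning on other edges,
\begin{equation}\label{eq:moderate}
 \max\{1/5,\;p_e-\eps/4\}\le\PP(\omega_e=1)\le p_e,\qquad \Var(\omega_e)\ge1/7 .
\end{equation}

\subsection{Series and parallel rules}\label{sec:sp}

The effective weights in the next lemma are classical~\cite{Sokal}.
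The conditional independence of the substituted cells is the one used for percolation in~\cite[Section~2]{Neroli}.

\begin{lemma}\label{lem:sp}
Let $G$ have arbitrary positive weights.
Each edge $e$ can be replaced by a path or a bundle of parallel edges $R_e$, with at most $C(1+|\log v_e|)$ edges and with moderate weights, so that the resulting graph $G'$ has the following properties.
If $\omega'\sim\phi_{G'}$ and $\omega_e$ indicates that $\omega'$ crosses $R_e$, then $\omega\sim\phi_G$.
Moreover, for every edge $e'$ of $R_e$ there are constants $b_e$ and $\lambda_e\ge1/3$ with
\[
 \E[\omega'_{e'}\mid\omega]=b_e+\lambda_e\omega_e .
\]
\end{lemma}

\begin{proof}
The number $k(\omega')$ equals $k(\omega)$ plus the number of clusters that lie inside some $R_e$ and avoid its two ends.
Hence $\omega$ has a random-cluster law, and, given $\omega$, the cells $R_e$ are independent, each with a law depending only on $\omega_e$.
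Summing over a cell with $j$ edges of weight $v$ gives the effective weight $v_e$:
\[
 1+v_e=(1+v)^j\quad\text{for a bundle},\qquad
 1+q/v_e=(1+q/v)^j\quad\text{for a path}.
\]
For $j\ge1$, consecutive intervals $[(3/2)^j,3^j]$ overlap, and so do consecutive intervals $[(1+q/2)^j,(1+2q)^j]$.
Thus bundles with $v\in[1/2,2]$ realise every $v_e\ge1/2$, and paths realise every $v_e<1/2$, with $j\le C(1+|\log v_e|)$.

In a bundle, $\omega_e=0$ forces $e'$ to be closed.
Given $\omega_e=1$, the edges are independently open with probability $v/(1+v)\ge1/3$, conditioned on at least one being open.
In a path, $\omega_e=1$ forces $e'$ to be open.
Given $\omega_e=0$, the edges are independently closed with probability $q/(q+v)\ge1/3$, conditioned on at least one being closed.
In both cases $\lambda_e\ge1/3$.
\end{proof}

\section{Why live edges cannot persist}\label{sec:shrink}

This section proves that live edges disappear at a rate strictly faster than $r^2$.
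Subsection~\ref{sec:regular} shows that the expected nullity in Bernoulli percolation is nearly quadratic at all but boundedly many scales.
Subsection~\ref{sec:split} shows that, at each such scale, a fixed proportion of the core breaks off as digons.
Subsection~\ref{sec:transfer} transfers the result to $q>1$.

Write $\PP_p$ and $\E_p$ for Bernoulli percolation, and put $N_G(p):=\E_p\nu(\omega)$.
By Russo's formula,
\begin{equation}\label{eq:russo}
 N_G'(p)=\sum_{e\in E}\PP_p(\text{the ends of $e$ are joined in }\omega\setminus\{e\}).
\end{equation}
Hence $N_G$ is convex, $N_G(0)=0$ and $0\le N_G'\le|E|$.

\subsection{Regular scales}\label{sec:regular}

\begin{definition}
Let $G$ have $m\ge1$ edges.
An integer $j\ge0$ is \emph{$\delta$-regular} for $G$ if some polynomial $Q$ of degree at most two satisfies
\[
 |N_G(p)-Q(p)|\le\delta\,4^{-j}m\qquad\text{whenever }|p-1/2|\le2^{-j-1}.
\]
\end{definition}

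\begin{lemma}\label{lem:regular}
For every $\delta>0$ there is $B=B(\delta)$ such that, for every graph, at most $B$ integers $j\ge0$ fail to be $\delta$-regular.
\end{lemma}

\begin{proof}
We may remove isolated vertices.
Since $N_G(p)=pm-|V|+\E_pk(\omega)$, it suffices to approximate $\E_pk(\omega)$.
Write $p=(1+u)/2$, so that the relevant range is $|u|\le2^{-j}$.

For a connected subgraph $A$, let $o(A)$ be its number of edges and $c(A)$ the number of other edges with an end in $A$.
Put $s(A):=o(A)+c(A)$, and let $\vol(A)\ge s(A)$ be the sum of the degrees in $G$ of its vertices.
The probability that $A$ is a cluster is $p^{o(A)}(1-p)^{c(A)}$.
The volumes of the clusters sum to $2m$, so
\begin{equation}\label{eq:volume}
 \sum_A\vol(A)\,\pi^{o(A)}(1-\pi)^{c(A)}=2m\qquad\text{for every }\pi\in[0,1].
\end{equation}
Let $\mathcal A_i$ consist of those $A$ with $4^i\le s(A)<4^{i+1}$, and define
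\[
 K_i(u):=\sum_{A\in\mathcal A_i}2^{-s(A)}(1+u)^{o(A)}(1-u)^{c(A)},\qquad
 a_i:=\frac1{2m}\sum_{A\in\mathcal A_i}2^{-s(A)}\vol(A).
\]
Then $\E_pk(\omega)=\sum_{i\ge0}K_i(u)$ and $\sum_{i\ge0}a_i=1$.

For complex $u$, put $\pi:=|1+u|^2/(2+2|u|^2)$, so that $1-\pi=|1-u|^2/(2+2|u|^2)$.
Using $1\le4^{-i}\vol(A)$ on $\mathcal A_i$, the Cauchy--Schwarz inequality and~\eqref{eq:volume}, we obtain
\begin{align}
 |K_i(u)|
 &\le4^{-i}(2ma_i)^{1/2}\Bigl(\sum_{A\in\mathcal A_i}\vol(A)(1+|u|^2)^{s(A)}\pi^{o(A)}(1-\pi)^{c(A)}\Bigr)^{1/2}\notag\\
 &\le2m\,4^{-i}a_i^{1/2}\exp(2\cdot4^i|u|^2).\label{eq:Ki}
\end{align}

Fix an integer $\ell\ge1$, let $u$ be real with $|u|\le2^{-j}$, and consider three ranges of $i$.

For $i\le j-\ell$, apply Cauchy's estimate on the circle of radius $2^{-i}$.
By~\eqref{eq:Ki}, $K_i(u)$ differs from its Taylor polynomial of degree two at zero by at most
\[
 2\mathrm e^2m\,4^{-i}\sum_{n\ge3}2^{(i-j)n}\le4\mathrm e^2m\,4^{-j}2^{i-j}.
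\]
These errors sum to at most $60\cdot2^{-\ell}4^{-j}m$.

For $i\ge j+\ell$, equation~\eqref{eq:volume} shows that the nonnegative terms $K_i(u)$ sum to at most $2m4^{-j-\ell}\le2^{-\ell}4^{-j}m$.

For $|i-j|<\ell$, equation~\eqref{eq:Ki} gives $|K_i(u)|\le C_\ell a_i^{1/2}4^{-j}m$, where $C_\ell:=2\cdot4^\ell\exp(2\cdot4^\ell)$.

Thus $j$ is $\delta$-regular whenever
\[
 61\cdot2^{-\ell}+C_\ell\sum_{|i-j|<\ell}a_i^{1/2}\le\delta.
\]
Choose $\ell$ with $61\cdot2^{-\ell}\le\delta/2$.
An irregular $j$ then lies within distance $\ell$ of an index $i$ with $a_i>(\delta/(4\ell C_\ell))^2$.
Since the $a_i$ sum to one, the number of such $j$ is bounded in terms of $\delta$.
\end{proof}

\subsection{Splitting off digons}\label{sec:split}

\begin{lemma}\label{lem:split}
There are absolute constants $\delta_0,\zeta\in(0,1)$ with the following property.
Let $H$ be a random loopless graph taking finitely many values, and put $n:=\E|E(H)|$ and $N(p):=\E N_H(p)$.
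If $|N-Q|\le\delta_0n$ on $[0,1]$ for some polynomial $Q$ of degree at most two, then
\[
 \E L(H[1/2])\le(1-\zeta)\,n/4 .
\]
\end{lemma}

\begin{proof}
Put $\xi:=2^{-2055}$, $h:=\xi/9$, $\delta_0:=h^2$ and $\zeta:=2\xi$.
Let $\beta:=Q''$, and let $D$ be the expected number of blocks of $H[1/2]$ that are digons.

\emph{Counting edges that are neither loops nor bridges.}
A kept edge is a loop if its ends are joined by contracted edges, which have density $1/4$.
It is a bridge unless its ends are joined by other undeleted edges, which have density $3/4$.
By~\eqref{eq:russo},
\[
 \E L(H[1/2])+2D=\tfrac12\bigl(N'(3/4)-N'(1/4)\bigr).
\]
On any interval of length $h$, the difference quotients of $N$ and $Q$ differ by at most $2hn$.
Comparing the intervals $[0,h]$ and $[1-h,1]$, and using $0\le N'\le n$, gives $\beta(1-h)\le(1+4h)n$.
Hence $\beta\le(1+6h)n\le2n$.
Comparing $[1/4-h,1/4]$ and $[3/4,3/4+h]$, and using convexity, gives
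$N'(3/4)-N'(1/4)\le\beta(1/2+h)+4hn$.
Therefore
\begin{equation}\label{eq:total}
 \E L(H[1/2])+2D\le\beta/4+3hn .
\end{equation}
If $\beta\le n/2$, this proves the lemma.
From now on assume $\beta>n/2$.

\emph{Many vertices of bounded degree lie on cycles.}
For a configuration $\omega$, let $\omega^\circ$ be the set of its edges that lie on open cycles, and let $z(\omega)$ be the number of vertices on open cycles.
Then $\nu(\omega)=\nu(\omega^\circ)\ge|\omega^\circ|-z(\omega)$.
At parameter $p$, equation~\eqref{eq:russo} shows that $|\omega^\circ|$ has mean $pN'(p)$.
At $p=1/4$, convexity therefore gives
\[
 \E z\ge\tfrac14N'(1/4)-N(1/4)\ge N(1/4)-2N(1/8)+N(0)\ge\frac\beta{64}-4h^2n\ge\frac n{256}.
\]
The expected number of vertices of degree greater than $1024$ is at most $n/512$.
Consequently, at $p=1/4$, the expected number of vertices of degree at most $1024$ on open cycles is at least $n/512$.

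\emph{Such vertices produce digons.}
Fix $H$ and a vertex $x$ of degree at most $1024$.
For two distinct edges $e,f$ at $x$, let $\pi_x(e,f)$ be the $\PP_{1/4}$-probability that their other ends are equal or joined by an open path in $H-x$.
Summing over unordered pairs,
\[
 \PP_{1/4}(x\text{ lies on an open cycle})\le\sum_{\{e,f\}}\pi_x(e,f).
\]
Consider the event that, in $H[1/2]$, the edges $e,f$ are kept, all other edges at $x$ are deleted, and the other ends of $e,f$ are equal or joined by contracted edges of $H-x$.
Its probability is at least $4^{-1023}\pi_x(e,f)$.
On this event $x$ has degree two in the minor and $\{e,f\}$ is a block.
Each digon arises in this way from at most two vertices $x$.
Hence $2D\ge4^{-1023}n/512=\xi n$, and~\eqref{eq:total} gives
\[
 \E L(H[1/2])\le\tfrac14(1+6h)n+3hn-\xi n=(1-\zeta)\,n/4 .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:shrink}
There are absolute constants $\gamma\in(0,1]$ and $C$ such that $\E L(G[r])\le Cr^{2+\gamma}|E|$ for every graph $G$ and every $r\in(0,1]$.
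\end{theorem}

\begin{proof}
We may assume that $G$ equals its core and has $m\ge1$ edges.
Put $x_j:=4^j\,\E L(G[2^{-j}])/m$, so that $x_0=1$.
Let $H$ be the core of $G[r]$ with $r=2^{-j}$; it is loopless.
Then $L(H[1/2])$ has the law of $L(G[r/2])$.
Only kept edges can be live, so $x_{j+1}\le2x_j$.

Percolation with parameter $t$ on $G[r]$, together with the contracted edges, is percolation with parameter $(1-r)/2+rt$ on $G$.
Its nullity in $G$ is the nullity of the contracted edges plus its nullity in $G[r]$.
In $N_{G[r]}(t)$, each loop contributes $t$, each bridge $0$ and each digon block $t^2$.
It follows that
\[
 N_G\bigl((1-r)/2+rt\bigr)-\E N_H(t)
\]
is a polynomial in $t$ of degree at most two.
If $x_j\ge1/2$, then $\E|E(H)|\ge4^{-j}m/2$.
If in addition $j$ is $(\delta_0/2)$-regular, Lemma~\ref{lem:split} gives $x_{j+1}\le(1-\zeta)x_j$.

Let $B=B(\delta_0/2)$, and choose an integer $J>B$ with $2^B(1-\zeta)^{J-B}<1/2$.
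By Lemma~\ref{lem:regular}, there is then some $j\in\{1,\ldots,J\}$, depending on $G$, with $x_j<1/2$.

Now let $y_i$ be the supremum of $4^i\,\E L(G[2^{-i}])/|E(G)|$ over all graphs with at least one edge.
Clearly $y_i\le2^i$.
For $i\ge J$, first substitute down to the scale $j$ just found, and then apply the definition of $y_{i-j}$ to the core of $G[2^{-j}]$.
This gives
\[
 y_i\le\tfrac12\max_{1\le j\le J}y_{i-j}.
\]
By induction $y_i\le2^{J+1}2^{-i/J}$, which is the assertion for $r=2^{-i}$ with $\gamma=1/J$.
The general case follows because $\E L(G[r])$ is nondecreasing in $r$.
\end{proof}

\subsection{From percolation to the random-cluster model}\label{sec:transfer}

Given a random configuration $\omega$ on a graph $\Gamma$, let $\Gamma\langle r\rangle$ be obtained as follows.
Keep each edge with probability $r$, independently of everything else.
Among the other edges, contract the open ones and delete the closed ones.

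\begin{lemma}\label{lem:domination}
Let $0<r\le1/6$.
Suppose that, for each edge $e$ of $\Gamma$, there is $p_e\in[1/3,2/3]$ such that the conditional probability that $e$ is open, given all other edges, always lies in $[p_e-r,p_e]$.
Then $\E L(\Gamma\langle r\rangle)\le Cr^{2+\gamma}|E(\Gamma)|$.
\end{lemma}

\begin{proof}
Sample $\omega$ edge by edge from independent uniform variables $U_e\in[0,1]$, declaring $e$ open when $U_e$ is at most its conditional probability given the earlier edges.
Then $e$ is open if $U_e\le p_e-r$ and closed if $U_e>p_e$.
Let $\Gamma^*$ be the minor that keeps, in addition to the edges of $\Gamma\langle r\rangle$, all edges with $p_e-r<U_e\le p_e$.
Thus $\Gamma\langle r\rangle$ is a minor of $\Gamma^*$.

In $\Gamma^*$ the edges are treated independently.
Edge $e$ is contracted with probability $(1-r)(p_e-r)\ge p_e-2r$ and deleted with probability $(1-r)(1-p_e)\ge1-p_e-2r$.
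We can therefore realise $\Gamma^*$ as a minor of a random minor $\Gamma^{**}$ in which these probabilities are exactly $p_e-2r$ and $1-p_e-2r$.
Finally, $\Gamma^{**}$ has the law of $\Gamma'[6r]$, where $\Gamma'$ contracts $e$ with probability $p_e-1/3$, deletes it with probability $2/3-p_e$ and keeps it otherwise.
Apply Theorem~\ref{thm:shrink} conditionally on $\Gamma'$.
\end{proof}

By~\eqref{eq:moderate}, the lemma applies to $\phi_G$ when the weights are moderate and $\eps\le r$.
We also need a version in which a prescribed set of edges is always kept.

\begin{lemma}\label{lem:terminals}
Let $G$ have moderate weights, let $S,T$ partition $E$, and let $0<r\le1/12$ with $\eps\le r$.
Keep all of $S$, keep each edge of $T$ independently with probability $r$, and reveal the rest under $\phi_G$.
Let $Y$ be the number of kept edges of $T$ that share a block of the resulting minor with an edge of $S$.
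Then
\[
 \E Y\le Cr^{2+\gamma}|T|+400|S| .
\]
\end{lemma}

\begin{proof}
Proceed in two stages, keeping the edges of $T$ first with probability $2r$ and then with probability $1/2$.
Call the two minors $H_1$ and $H_2$.
A \emph{terminal} is an end of an edge of $S$.
A \emph{link} is a path of edges of $T$ between two distinct terminals, with no terminal in its interior.

Let $\Gamma$ be obtained from $G$ by deleting $S$ and identifying all terminals, and let $\Gamma_1$ be obtained in the same way from $H_1$.
Then $\Gamma_1=\Gamma\langle2r\rangle$ for the restriction of $\omega$ to $T$.
This restriction satisfies the hypothesis of Lemma~\ref{lem:domination}, so $\E L(\Gamma_1)\le Cr^{2+\gamma}|T|$.

Let $f$ be counted by $Y$.
It lies on a cycle of $H_2$ containing an edge of $S$, and hence on a link of $H_2$.
Inserting contracted edges, we find a link of $H_1$ through $f$ whose ends are not identified in $H_2$.
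This link is a cycle of $\Gamma_1$.
Either $f$ is live in $\Gamma_1$, or the link has at most two edges and is itself a block of $\Gamma_1$.
Call links of the latter kind \emph{short}; they are pairwise edge-disjoint.
Thus $Y\le L(\Gamma_1)+2X$, where $X$ counts the short links whose ends are not identified in $H_2$.

Condition on the first stage, and carry out the second stage on the short links one at a time.
By~\eqref{eq:moderate}, each edge is contracted with conditional probability at least $1/10$.
Each short link is therefore completely contracted with conditional probability at least $1/100$.
Call a short link \emph{fresh} if its ends are not joined by earlier completely contracted links.
Every link counted by $X$ is fresh.
There are at most $2|S|$ terminals, so at most $2|S|$ fresh links are completely contracted.
The expected number of fresh links is consequently at most $200|S|$.
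\end{proof}

\section{Greedy conditioning and the covariance bound}\label{sec:cov}

Revealing edges changes the covariances between the remaining edges.
Subsection~\ref{sec:greedy} shows that the total change is quadratic in the size of the covariances, provided that the least influential edge is always revealed first.
Subsection~\ref{sec:bootstrap} combines this with Section~\ref{sec:shrink}.
Weights are moderate until the final theorem of the section.

For disjoint edge sets $S,T$, put
\[
 \Psi_G(S,T):=\sum_{e\in S,\ f\in T}\Cov(\omega_e,\omega_f).
\]
By Lemma~\ref{lem:standard}, this is nonnegative and nondecreasing in both sets.
We compare it with the following function.
Let $c:=\gamma/24$, and for $a,b>0$ define
\[
 w(a,b):=\sqrt{ab}\;\psi\bigl(\log(a/b)\bigr),\qquad
 \psi(x):=\frac{\mathrm e^{-c|x|}}{(1+c|x|/2)^2}.
\]
Put $w(a,b):=0$ if $ab=0$.

\begin{lemma}\label{lem:w}
The function $w$ is symmetric, nondecreasing in each variable, and lies between $\min\{a,b\}$ and $\max\{a,b\}$.
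Moreover,
\begin{align}
 t^{1/2-2c}\,w(a,b)\le w(a,tb)&\le t\,w(a,b)&&(t\ge1),\label{eq:wscale}\\
 \sum_{u\ge1}\frac{w(a,u)\,w(b,u)}{u^2}&\le Cw(a,b)&&(a,b\ge1).\label{eq:wconv}
\end{align}
\end{lemma}

\begin{proof}
The function $\log\psi$ is $2c$-Lipschitz, which gives~\eqref{eq:wscale}.
The first assertions follow from this and $w(a,a)=a$.

Put $\rho(x):=(1+c|x|/2)^{-2}$.
For real $x,y$ we have $|x|+|y|\ge|x-y|$, so one of $|x|,|y|$ is at least $|x-y|/2$.
Hence $\psi(x)\psi(y)\le4\psi(x-y)(\rho(x)+\rho(y))$.
Taking $x=\log(u/a)$ and $y=\log(u/b)$ bounds the sum in~\eqref{eq:wconv} by
\[
 4w(a,b)\sum_{u\ge1}\frac{\rho(\log(u/a))+\rho(\log(u/b))}{u}.
\]
The integers $u$ with $\log u$ in a given unit interval have reciprocal sum at most two.
The last sum is therefore bounded independently of $a$ and $b$.
\end{proof}

\begin{definition}\label{def:eta}
For $m\ge2$, let $\eta=\eta_m(q)$ be the least number such that
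\[
 \Psi_G(S,E\setminus S)\le\eta\,w(|S|,|E\setminus S|)
\]
for all graphs with at most $m$ edges, all moderate weights and all $S\subseteq E$.
\end{definition}

Up to isolated vertices there are finitely many such graphs, and the weights range over a compact set.
Thus $\eta_m$ is continuous in $q$, and $\eta_m(1)=0$.

\subsection{Revealing the least influential edge}\label{sec:greedy}

\begin{lemma}\label{lem:greedy}
Suppose that $\eta\le1$.
Let $G$ have at most $m$ edges, let $S,T$ be disjoint edge sets, and let $H$ be the random minor obtained by revealing all edges outside $S\cup T$.
Then
\begin{align}
 \Psi_G(S,T)&\le C\eta\,w(|S|,|T|),\label{eq:greedy1}\\
 \Psi_G(S,T)&\le\E\Psi_H(S,T)+C\eta^2\,w(|S|,|T|).\label{eq:greedy2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $1\le a:=|S|\le b:=|T|$.
Reveal the edges outside $S\cup T$ one at a time.
At a given step, let $\Psi$ refer to the current minor, let $U$ be the set of edges still to be revealed, and put $u:=|U|$.
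Choose $g\in U$ to minimise $\Psi(S,\{g\})\Psi(T,\{g\})$.
By nonnegativity and the Cauchy--Schwarz inequality, this minimum is at most $\Psi(S,U)\Psi(T,U)/u^2$.
Let $\Psi'$ refer to the minor after $g$ is revealed.
The law of total covariance and~\eqref{eq:moderate} give
\begin{equation}\label{eq:step}
 \Psi(S,T)-\E\Psi'(S,T)
 =\frac{\Psi(S,\{g\})\,\Psi(T,\{g\})}{\Var(\omega_g)}
 \le\frac{7\,\Psi(S,U)\,\Psi(T,U)}{u^2}.
\end{equation}

While $u>b$, Definition~\ref{def:eta} and~\eqref{eq:wscale} give
\[
 \Psi(S,U)\le\Psi(S,T\cup U)\le\eta\,w(a,b+u)\le2\eta\,w(a,u),
\]
and in the same way $\Psi(T,U)\le2\eta\,w(b,u)$.
By~\eqref{eq:wconv}, the steps with $u>b$ contribute at most $C\eta^2w(a,b)$ in total.
Once $u\le b$, we have $\Psi(S,T)\le\Psi(S,T\cup U)\le2\eta\,w(a,b)$.
This proves~\eqref{eq:greedy1}.

Now run the procedure until $U$ is empty.
At every step, apply~\eqref{eq:greedy1} in the current minor to the pairs $(S,U)$ and $(T,U)$.
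The right side of~\eqref{eq:step} is then at most $C\eta^2w(a,u)w(b,u)/u^2$.
The final minor is $H$, whatever order was used, so summing with~\eqref{eq:wconv} proves~\eqref{eq:greedy2}.
\end{proof}

\subsection{Closing the renormalisation}\label{sec:bootstrap}

\begin{proposition}\label{prop:bootstrap}
There are absolute constants $\eps_0>0$ and $C$ such that $\eta_m(1+\eps)\le C\eps$ for all $m\ge2$ and all $\eps\in[0,\eps_0]$.
\end{proposition}

\begin{proof}
We choose absolute constants $0<s\le r\le1/12$ below.
Suppose that $\eps\le s$ and $\eta\le1$.
Let $G$ have at most $m$ edges, and let $S,T$ partition $E$, with $1\le a:=|S|\le b:=|T|$.

\emph{The unbalanced case $a\le r^{2+\gamma}b$.}
Let $T_r$ contain each edge of $T$ independently with probability $r$, and let $H$ be obtained by revealing $T\setminus T_r$.
By linearity and~\eqref{eq:greedy2},
\[
 \Psi_G(S,T)=r^{-1}\E\Psi_G(S,T_r)
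 \le r^{-1}\E\Psi_H(S,T_r)+Cr^{-1}\eta^2w(a,b).
\]
Only the blocks of $H$ that meet $S$ contribute to $\Psi_H(S,T_r)$.
Applying Definition~\ref{def:eta} to their union gives $\Psi_H(S,T_r)\le\eta\,w(a,Y)$, with $Y$ as in Lemma~\ref{lem:terminals}.
By that lemma, $\E Y\le y:=C_1r^{2+\gamma}b$ for an absolute constant $C_1\ge1$ independent of $r$.
Fix $r$ so small that $2C_1r^{\gamma/4}\le1/2$; in particular $y\le b$.
By Lemma~\ref{lem:w}, $w(a,Y)\le(1+Y/y)w(a,y)$, and so
\[
 r^{-1}\E w(a,Y)\le2r^{-1}(y/b)^{1/2-2c}w(a,b)\le2C_1r^{\gamma/4}w(a,b)\le\tfrac12w(a,b).
\]
Here we used $(2+\gamma)(1/2-2c)-1\ge\gamma/2-6c=\gamma/4$.
Therefore
\[
 \Psi_G(S,T)\le\bigl(\eta/2+Cr^{-1}\eta^2\bigr)w(a,b).
\]

\emph{The balanced case $a>r^{2+\gamma}b$.}
Now $|E|\le2r^{-3}a\le2r^{-3}w(a,b)$.
Keep every edge independently with probability $s$, and let $S_s,T_s$ be the kept parts of $S,T$.
By linearity and~\eqref{eq:greedy2},
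\[
 \Psi_G(S,T)=s^{-2}\E\Psi_G(S_s,T_s)
 \le s^{-2}\E\Psi_{G\langle s\rangle}(S_s,T_s)+Cs^{-2}\eta^2|E|.
\]
The core of $G\langle s\rangle$ contributes at most $\eta L(G\langle s\rangle)$ to $\Psi_{G\langle s\rangle}(S_s,T_s)$.
Loops and bridges contribute nothing.
By~\eqref{eq:moderate}, the two edges of a digon have covariance at most $\eps$.
Lemma~\ref{lem:domination} therefore gives
\[
 \Psi_G(S,T)\le2r^{-3}\bigl(C_2s^\gamma\eta+s^{-2}\eps+Cs^{-2}\eta^2\bigr)w(a,b),
\]
with $C_2$ absolute and independent of $s$.
Fix $s\le r$ so small that $2r^{-3}C_2s^\gamma\le1/2$.

\emph{Conclusion.}
The two cases together give an absolute constant $C_3\ge1$ such that
\[
 \eta\le\eta/2+C_3(\eps+\eta^2)\qquad\text{whenever }\eps\le s\text{ and }\eta\le1 .
\]
In particular, $\eta\le1/(4C_3)$ implies $\eta\le4C_3\eps$.
Put $\eps_0:=\min\{s,1/(32C_3^2)\}$.
For $\eps\le\eps_0$, the value $\eta_m(1+\eps)$ cannot lie in the interval $(1/(8C_3),1/(4C_3)]$.
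It is continuous in $\eps$ and vanishes at $\eps=0$, so it stays below this interval.
Hence $\eta_m(1+\eps)\le4C_3\eps$, for every $m$.
\end{proof}

\begin{corollary}\label{cor:SI}
There are absolute constants $q_0\in(1,2)$ and $C_4$ such that, for $1\le q\le q_0$, the number $\theta:=C_4(q-1)$ is at most $1/3$ and
\[
 \Var\Bigl(\sum_ea_e\omega_e\Bigr)\le(1+\theta)\sum_ea_e^2\Var(\omega_e)
\]
for every graph with moderate weights and all real $a_e$.
\end{corollary}

\begin{proof}
Take $\eps$ so small that Proposition~\ref{prop:bootstrap} gives $\eta_m\le C\eps\le1$ for all $m$.
Let $S,T$ be any edge sets, and let $X$ be a uniformly random subset of $E$.
By~\eqref{eq:greedy1},
\[
 \sum_{e\in S,\ f\in T,\ e\ne f}\Cov(\omega_e,\omega_f)
 =4\,\E\Psi_G(S\cap X,T\setminus X)\le C\eps\,w(|S|,|T|).
\]
Rank the edges in decreasing order of $|a_e|$.
Let $E_i$ consist of the edges with rank in $[2^i,2^{i+1})$, and let $\alpha_i:=\max_{e\in E_i}|a_e|$.
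Then $\sum_i2^i\alpha_i^2\le3\sum_ea_e^2$, and
\[
 \sum_{e\ne f}|a_ea_f|\Cov(\omega_e,\omega_f)
 \le C\eps\sum_{i,j}\alpha_i\alpha_j\,2^{(i+j)/2}\,2^{-c|i-j|}
 \le C\eps\sum_ea_e^2 .
\]
Since $\Var(\omega_e)\ge1/7$, this proves the inequality.
Finally, decrease $q_0$ so that $\theta\le1/3$.
\end{proof}

\begin{theorem}\label{thm:cov}
For every $q\in[1,q_0]$, every graph, all positive edge weights and all real numbers $a_e$,
\[
 \Var\Bigl(\sum_{e}a_e\omega_e\Bigr)\le3\sum_{e}a_e^2 .
\]
\end{theorem}

\begin{proof}
Take $G'$ from Lemma~\ref{lem:sp}, choose one edge $e'$ in each cell $R_e$, and put $F:=\sum_ea_e\lambda_e^{-1}\omega'_{e'}$.
Then $\E[F\mid\omega]$ equals $\sum_ea_e\omega_e$ plus a constant.
Conditional expectation does not increase variance, and Corollary~\ref{cor:SI} gives
$\Var F\le\frac43\cdot9\cdot\frac14\sum_ea_e^2$.
\end{proof}

\section{How uniqueness and rapid mixing follow}\label{sec:consequences}

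Because Theorem~\ref{thm:cov} holds on every finite graph, it holds for both free and wired boundary conditions.
Subsection~\ref{sec:unique} uses this to prove uniqueness.
Subsection~\ref{sec:mix} uses Corollary~\ref{cor:SI} on all minors to prove rapid mixing.

\subsection{A unique measure at every parameter}\label{sec:unique}

We recall the facts about infinite volume that we need; see~\cite[Chapter~4]{Grimmett}.
For a finite vertex set $\Lambda$, let $E_\Lambda$ be the set of edges with both ends in $\Lambda$, and let $\partial\Lambda$ be the set of its vertices with a neighbour outside $\Lambda$.
The free measure $\phi^0_\Lambda$ is the random-cluster measure of $(\Lambda,E_\Lambda)$.
The wired measure $\phi^1_\Lambda$ is that of the same graph with $\partial\Lambda$ identified to one vertex.
For $q\ge1$ they converge, as $\Lambda$ increases, to automorphism-invariant measures $\phi^0_{p,q}$ and $\phi^1_{p,q}$.
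On $E_\Lambda$ these satisfy the stochastic inequalities
\begin{equation}\label{eq:order}
 \phi^0_\Lambda\le\phi^0_{p,q}\le\phi^1_{p,q}\le\phi^1_\Lambda .
\end{equation}
Every infinite-volume random-cluster measure lies between $\phi^0_{p,q}$ and $\phi^1_{p,q}$.

\begin{theorem}\label{thm:unique}
Let $1\le q\le q_0$.
On $\Z^d$, and on every infinite, connected, locally finite, amenable quasi-transitive graph, $\phi^0_{p,q}=\phi^1_{p,q}$ for all $p\in(0,1)$.
On $\Z^d$, the pressure per edge is continuously differentiable in $t=\log(p/(1-p))$, and its derivative is $3$-Lipschitz.
\end{theorem}

\begin{proof}
Give every edge the weight $\mathrm e^t$, and let $Z^0_\Lambda(t)$ and $Z^1_\Lambda(t)$ be the two partition functions.
The first and second derivatives of $\log Z^i_\Lambda$ are the mean and variance of $|\omega|$ under $\phi^i_\Lambda$.
By Theorem~\ref{thm:cov}, the second derivative lies in $[0,3|E_\Lambda|]$.

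Put $D:=\log Z^1_\Lambda-\log Z^0_\Lambda$.
Then $-|\partial\Lambda|\log q\le D\le0$ and $|D''|\le3|E_\Lambda|$ on the whole real line.
For every $h>0$, Taylor's formula gives
$hD'(t)\le|\partial\Lambda|\log q+\frac32|E_\Lambda|h^2$.
Optimising over $h$, we obtain
\begin{equation}\label{eq:gap}
 \sum_{e\in E_\Lambda}\bigl(\phi^1_\Lambda(\omega_e=1)-\phi^0_\Lambda(\omega_e=1)\bigr)
 =D'(t)\le\sqrt{6\,|E_\Lambda|\,|\partial\Lambda|\log q}.
\end{equation}

By amenability, we can choose sets $\Lambda$ with $|\partial\Lambda|/|\Lambda|\to0$.
Degrees are bounded, so the right side of~\eqref{eq:gap} is $o(|\Lambda|)$.
Every vertex is within bounded distance of each edge orbit, so each orbit has at least a constant multiple of $|\Lambda|$ edges in $E_\Lambda$ for all late sets in the sequence.
By~\eqref{eq:order} and invariance, $\phi^0_{p,q}(\omega_e=1)=\phi^1_{p,q}(\omega_e=1)$ for every $e$.
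Two stochastically ordered measures with the same one-edge marginals are equal.

On $\Z^d$, let $\Lambda$ run through boxes.
By~\eqref{eq:order} and~\eqref{eq:gap}, the functions $|E_\Lambda|^{-1}(\log Z^0_\Lambda)'(t)$ converge uniformly to the infinite-volume edge density.
Each is $3$-Lipschitz.
Their limit is therefore $3$-Lipschitz, and it is the derivative of the pressure $\lim|E_\Lambda|^{-1}\log Z^0_\Lambda(t)$.
\end{proof}

\subsection{Sampling and counting on every graph}\label{sec:mix}

One step of the heat-bath Glauber dynamics chooses an edge uniformly and resamples it given the others.
Write $\Var_e$ for the conditional variance given all edges except $e$.
The Dirichlet form of the dynamics is $m^{-1}\sum_e\E\Var_e(F)$, and its transition operator is positive semidefinite.

\begin{theorem}\label{thm:mix}
Let $1\le q\le q_0$.
On a graph with $m$ edges and $\kapp\iffalse\fi a:=1+\max_e|\log v_e|$, the heat-bath Glauber dynamics has relaxation time at most $C(\kappa m)^{1+C(q-1)}$, where $C$ is an absolute constant.
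\end{theorem}

\begin{proof}
For moderate weights we follow the local-to-global argument of~\cite{ALO}.
Let $P_n$ be the best constant such that $\Var F\le P_n\sum_e\E\Var_e(F)$ for all functions $F$ on all graphs with $n$ edges and moderate weights.
Thus $P_1=1$.

Let $n\ge2$, and put $a_g:=\Cov(F,\omega_g)/\Var(\omega_g)$.
Then
\[
 \Sigma:=\sum_g\Var\bigl(\E[F\mid\omega_g]\bigr)=\sum_ga_g^2\Var(\omega_g)=\Cov\Bigl(F,\sum_ga_g\omega_g\Bigr).
\]
The Cauchy--Schwarz inequality and Corollary~\ref{cor:SI} give $\Sigma\le(1+\theta)\Var F$.
Conditioning on $\omega_g$ gives a minor with $n-1$ edges, so
\[
 (n-1-\theta)\Var F\le\sum_g\E\Var(F\mid\omega_g)\le(n-1)P_{n-1}\sum_e\E\Var_e(F).
\]
Since $\theta\le1/3$, it follows that
$P_n\le\prod_{j=1}^{n-1}(1-\theta/j)^{-1}\le(\mathrm en)^{2\theta}$.

For general weights, take $G'$ from Lemma~\ref{lem:sp} and regard $F(\omega)$ as a function of $\omega'$.
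Each cell has at most $C\kappa$ edges.
If $e'$ belongs to $R_e$, the edges other than $e'$ determine $\omega_f$ for all $f\ne e$, and so $\E\Var_{e'}(F)\le\E\Var_e(F)$.
Hence
\[
 \Var F\le C\kappa\,(C\kappa m)^{2\theta}\sum_{e\in E}\E\Var_e(F),
\]
which is the required bound on the relaxation time.
\end{proof}

\begin{corollary}\label{cor:fpras}
For each rational $q\in[1,q_0]$, there is a fully polynomial randomised approximation scheme for $Z_G$, where the input is an arbitrary graph with positive rational weights.
In particular, there is such a scheme for the Tutte polynomial $T(G;x,y)$ at every rational point with $x,y>1$ and $1\le(x-1)(y-1)\le q_0$.
\end{corollary}

\begin{proof}
The least likely configuration satisfies $\log(1/\phi_G(\omega))\le C\kappa m$.
By Theorem~\ref{thm:mix} and~\cite[Chapter~12]{LP}, the dynamics comes within total variation distance $\delta$ of $\phi_G$ in time polynomial in $m$, $\kappa$ and $\log(1/\delta)$.
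For every edge $e$,
\[
 Z_G=\frac{Z_{G\setminus e}}{\phi_G(\omega_e=0)}=\frac{v_e\,Z_{G/e}}{\phi_G(\omega_e=1)} .
\]
By Lemma~\ref{lem:standard}, the first denominator is at least $1/2$ if $v_e\le1$, and the second is at least $1/3$ if $v_e>1$.
Removing the edges one at a time thus expresses $Z_G$, up to an explicit factor, as a product of $m$ reciprocals of probabilities that are at least $1/3$.
Each can be estimated by sampling from a minor of $G$, as in~\cite{JVV}.
Finally, $T(G;x,y)=(x-1)^{-k(E)}(y-1)^{-|V|}Z_G$ for $q=(x-1)(y-1)$ and $v_e=y-1$.
\end{proof}

\subsection{Discussion}

In renormalisation terms, the cluster weight couples pairs of edges, and such a coupling is marginal when the live volume scales as $r^2$.
Theorem~\ref{thm:shrink} shows that percolation stays a fixed distance from this marginal case on every graph.
The contributions of successive scales are then summable, and a small change of $q$ cannot build up into a first-order transition.

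Three questions remain open.
\begin{enumerate}
\item Do uniqueness and polynomial mixing hold for all $q\in(1,2)$?
Polynomial mixing fails beyond $q=2$~\cite{GLP}.
The specific heat of the three-dimensional Ising model is predicted to diverge as a power, so we expect the uniform bound of Theorem~\ref{thm:cov} to fail slightly below $q=2$.
A different estimate would then be needed for the full interval.
\item For $1<q\le q_0$ and $d\ge3$, are all clusters finite under the unique critical measure on $\Z^d$?
Theorem~\ref{thm:unique} reduces the continuity of the order parameter to this question for the free measure.
\item For fixed weights and $q$ near one, is the relaxation time $O(m)$ on every graph?
\end{enumerate}

\end{document}
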